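\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
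\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Nearly Exponential Growth of Torsion in the Homology of Congruence Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{intro}
Let $M$ be a closed congruence arithmetic hyperbolic 3-manifold. For strongly acyclic local systems, Bergeron and Venkatesh \cite{BV} proved that homological torsion grows exponentially with the volume in cofinal towers of congruence covers of $M$.

They conjectured the same for $H_1(M,\IZ)$. With trivial coefficients their method is obstructed by regulators and by small eigenvalues of the 1-form Laplacian, which Lipnowski and Stern \cite{LS} studied for this reason. We give a $p$-adic argument which avoids both obstructions. It shows unconditionally that $\log |H_1(M,\IZ)_{\tors}| = \vol(M)^{1-o(1)}$ along a sequence of congruence manifolds.

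\subsection{Main results}
Let $F$ be a number field of degree $d$ with exactly one complex place. Let $B$ be a quaternion algebra over $F$, ramified at every real place, and let $\mathcal{O} \subset B$ be a maximal order. The norm one group $\mathcal{O}^1$ acts on $\IH^3$ with finite covolume. A hyperbolic 3-orbifold is \emph{congruence} if its group contains the image of a principal congruence subgroup of some such $\mathcal{O}^1$.

Given a prime $p$, set
$$t_i(M) := \dim_{\IF_p} \left( H_i(M,\IZ)_{\tors} \otimes \IF_p \right).$$
Then $\log |H_i(M,\IZ)_{\tors}| \geq t_i(M) \log p$. Writing $b_i(M)$ for the rational betti number, the universal coefficient theorem gives
\begin{equation} \label{uct}
b_i(M,\IF_p) - b_i(M) = t_i(M) + t_{i-1}(M).
\end{equation}

\begin{theorem}[Nearly Exponential Growth] \label{intronearlyexponential}
There are a constant $C$ and a sequence of closed congruence hyperbolic 3-manifolds $M_j$, with injectivity radius tending to infinity, such that
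$$\log |H_1(M_j,\IZ)_{\tors}| \geq \vol(M_j) \cdot \exp\left( -C \sqrt{\log \vol(M_j)} \right).$$
\end{theorem}

Closed hyperbolic 3-manifolds of injectivity radius at least 1 satisfy $\log |H_1(M,\IZ)_{\tors}| \ll \vol(M)$, by Hadamard's inequality for a triangulation of bounded geometry. So the power of the volume in Theorem \ref{intronearlyexponential} is optimal.

The degree of $F$ tends to infinity in Theorem \ref{intronearlyexponential}. We also obtain a bound in each commensurability class. By a \emph{regular $p$-tower} over $M_0$ we mean a sequence of congruence manifolds $M_1 \leftarrow M_2 \leftarrow \cdots$ covering $M_0$, such that the groups $\pi_1(M_j)$ are normal of $p$-power index in $\pi_1(M_1)$ and have trivial intersection.

\begin{theorem}[Growth over a Fixed Base] \label{introfixed}
Let $M_0$ be any congruence hyperbolic 3-orbifold, closed or cusped, attached to $(F,B)$. Let $p$ be an odd prime such that $B$ is unramified at the primes above $p$. There is a regular $p$-tower over $M_0$ with
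$$t_1(M_j) \gg \vol(M_j)^{1 - \frac{1}{3d}}.$$
In particular, $\log |H_1(M_j,\IZ)_{\tors}| \gg \vol(M_j)^{5/6}$. If only one prime of $F$ lies above $p$, the coverings $M_{j+1} \to M_j$ can be taken to have bounded degree.
\end{theorem}

The method applies to other locally symmetric spaces. We use the same terminology for them.

\begin{theorem}[Growth for $\SL_3(\IZ)$] \label{introsl3}
For every prime $p \geq 5$ there is a regular $p$-tower over $\SL_3(\IZ) \backslash \SL_3(\IR)/\mathrm{SO}(3)$ with $t_2(M_j) \gg \vol(M_j)^{7/8}$.
\end{theorem}

The \emph{fundamental rank} of a symmetric space $X = G_\infty/K_\infty$ is the difference between the ranks of the complexified Lie algebras of $G_\infty$ and $K_\infty$. It equals 1 for odd-dimensional hyperbolic spaces and for $\SL_3(\IR)/\mathrm{SO}(3)$.

\begin{theorem}[Growth in Positive Fundamental Rank] \label{introgeneral}
Let $\bG$ be a simply connected, absolutely almost simple group over a number field $F$ of degree $d$. Suppose that the symmetric space $X$ of $\bG(F \otimes \IR)$ has positive fundamental rank and that $d > 2 \dim X$. Let $M_0$ be the quotient of $X$ by a congruence subgroup of $\bG(F)$. For infinitely many primes $p$, there is a regular $p$-tower over $M_0$ with
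$$\sum_i t_i(M_j) \gg \vol(M_j)^{1 - \frac{\dim X}{d \dim \bG}}.$$
Consequently, for every $\epsilon > 0$, every irreducible symmetric space of noncompact type and positive fundamental rank has a regular $p$-tower of closed quotients, for some $p$, with $\sum_i \log |H_i(M_j,\IZ)_{\tors}| \gg \vol(M_j)^{1-\epsilon}$.
\end{theorem}

\subsection{Motivation: Small eigenvalues and the Bergeron--Venkatesh conjecture} \label{motivation}
For a cofinal congruence tower of closed hyperbolic 3-manifolds, the conjecture of \cite{BV} reads
\begin{equation} \label{bvconjecture}
\lim_{j \to \infty} \frac{\log |H_1(M_j,\IZ)_{\tors}|}{\vol(M_j)} = \frac{1}{6\pi}.
\end{equation}
L\^{e} \cite{Le} proved the upper bound. Bergeron, \c{S}eng\"{u}n and Venkatesh \cite{BSV} deduced \eqref{bvconjecture} from the Cheeger--M\"{u}ller theorem under three hypotheses, concerning betti numbers, small 1-form eigenvalues, and the complexity of 2-cycles. For rational homology spheres, Lipnowski and Stern \cite{LS} replaced these by a count of small eigenvalues and a bound on the stable area of short loops. Neither set of hypotheses has been verified for any congruence tower. Outside the congruence setting, Guo \cite{Guo} has found cofinal towers of cusped manifolds with no torsion at all.

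The work closest to ours is that of Calegari and Emerton. For the principal congruence covers $M(p^n)$ of a congruence hyperbolic 3-manifold, they proved
\begin{equation} \label{twobounds}
b_1(M(p^n)) \ll \vol(M(p^n))^{1 - \frac{1}{3d}} \ll b_1(M(p^n),\IF_p).
\end{equation}
The first inequality is in \cite{CE1} (see also \cite[Theorem 1.1]{BLLS}) and the second is in \cite{CE2}. For a rationally acyclic local system, a lower bound on mod $p$ homology is automatically a lower bound on torsion; compare \cite[\S 9]{BL}. For trivial coefficients, the two exponents in \eqref{twobounds} coincide, so these bounds leave open the possibility that all the mod $p$ classes lift to characteristic zero.

We separate the two kinds of homology by a positivity argument. The $p$-adic group acts on the rational cohomology of its congruence tower. The character of this action assigns to a compact open subgroup the corresponding normalized betti number. Normalized mod $p$ betti numbers cannot increase in cyclic covers of degree $p$. So if there were no torsion, the character would be a \emph{positive} measure near the identity. But a positive measure which is invariant under conjugation cannot give small neighborhoods of the identity as much mass as \eqref{twobounds} would then require, unless it has an atom. An atom is excluded by the vanishing of $L^2$-betti numbers.

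Conjugation by the noncompact $p$-adic group was used earlier by Marshall \cite{Marshall} to prove upper bounds for cohomology. To our knowledge, its combination with positivity to produce torsion is new.

\begin{remark}
We do not prove \eqref{bvconjecture} or exponential growth, and we obtain no new bound on 1-form eigenvalues. Our torsion is $p$-torsion, where $p$ divides the level. Our groups have bounded index in principal congruence subgroups, but need not be principal themselves.

When one prime lies above $p$, the towers of Theorem \ref{introfixed} stay within bounded degree of the $M(p^n)$. By \cite[Theorem 1.1]{CE2}, the exponent for $t_1$ is then optimal for such towers, unless the $M(p^n)$ already have exponential torsion growth.
\end{remark}

\subsection{Outline}
\begin{itemize}
\item
In \S \ref{modp}, we prove the lower bounds for mod $p$ betti numbers that we need. In dimension 3 we make them uniform in the base manifold.

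\item
In \S \ref{character}, we show that the character is positive up to an error controlled by torsion.

\item
\S \ref{conjugates} contains the main estimate, Corollary \ref{descent}: normalized rational betti numbers decay quickly unless there is much torsion. Theorem \ref{criterion} turns it into a criterion for torsion growth.

\item
In \S \ref{applications}, we deduce the four theorems stated above.

\item
Appendix \ref{fields} recalls the number fields used for Theorem \ref{intronearlyexponential}.
\end{itemize}

\section{Lower bounds for mod $p$ betti numbers} \label{modp}
Let $p$ be odd and let $U$ be a uniform pro-$p$ group of dimension $D$, with minimal generating set $g_1,\ldots,g_D$. Set $R_n = \IF_p[U/U^{p^n}]$ and $\Omega = \varprojlim R_n$. Filter these rings by the powers of their augmentation ideals. By Lazard's theorem \cite[Chapter 7]{DDMS}, $\gr \Omega$ is the polynomial ring $S = \IF_p[x_1,\ldots,x_D]$ on the classes $x_u$ of $g_u - 1$. Since $(g_u-1)^{p^n} = 0$ in $R_n$ and $\dim R_n = p^{Dn}$,
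\begin{equation} \label{truncated}
\gr R_n = S/(x_1^{p^n},\ldots,x_D^{p^n}).
\end{equation}

Let $Y$ be a finite connected CW complex with a homomorphism $\pi_1(Y) \to U$ of dense image. Let $Y_n$ be the cover with deck group $U/U^{p^n}$.

Bounds of the following kind are due to Calegari and Emerton \cite{CE2,CE3}. We include proofs, since Theorem \ref{intronearlyexponential} needs explicit constants. The first proof is a Golod--Shafarevich argument, in the manner of Lackenby \cite{Lackenby}.

\subsection{3-manifolds}

\begin{proposition} \label{threemanifold}
Suppose $Y$ is a compact orientable 3-manifold whose boundary is empty or a union of tori, and suppose $D \geq 6$. Then for every $n \geq 1$,
$$b_1(Y_n,\IF_p) \geq \frac{b_1(Y,\IF_p)}{2D} \cdot p^{(D-1)n} \geq \frac{1}{2} \, p^{(D-1)n}.$$
\end{proposition}

\begin{proof}
Let $r = b_1(Y,\IF_p)$. Then $r \geq D$, because $\pi_1(Y)$ surjects onto $U/U^p$. Let $I$ be the augmentation ideal of the local ring $R = R_n$. Set $w_j = \dim R/I^j$ and $a_j = w_{j+1} - w_j$. Choose $j$ with $a_j$ maximal. By \eqref{truncated}, $1 \leq j \leq D(p^n-1)$ and
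$$a_j \geq \frac{p^{Dn}}{D(p^n-1)+1} \geq \frac{p^{(D-1)n}}{D}.$$

The mod $p$ chain complex of $Y_n$ is homotopy equivalent to a complex $C_\bullet$ of free left $R$-modules with $\partial C_\bullet \subset I C_\bullet$. The rank of $C_i$ is $b_i(Y,\IF_p)$. So the ranks are $(1,r,r,1)$ if $Y$ is closed and $(1,r,r-1,0)$ otherwise. We compare the images of the cycles and of the boundaries in $C_1/I^{j+1}C_1$.

Since $Y_n$ is connected, $\partial C_1 = I$, and so $\partial(I^{j+1}C_1) = I^{j+2}$. The image of the cycles is therefore the kernel of the surjection $C_1/I^{j+1}C_1 \to I/I^{j+2}$. Its dimension is $r w_{j+1} - w_{j+2} + 1$.

The image of the boundaries is a quotient of $C_2/(I^jC_2 + \partial C_3)$. We claim that
\begin{equation} \label{boundaries}
\dim C_2/(I^jC_2 + \partial C_3) \leq r w_j - w_{j-1}.
\end{equation}
This is clear if $Y$ has boundary. If $Y$ is closed, write the top differential as $y \mapsto (yz_1,\ldots,yz_r)$. Its kernel is one-dimensional, and it is the left annihilator of the right ideal $\sum z_u R \subset I$. As $R$ is a Frobenius algebra, this ideal has codimension one and equals $I$. So $\partial y \in I^jC_2$ exactly when $yI \subset I^j$. In the ring \eqref{truncated}, a nonzero homogeneous element below the top degree is not killed by all the $x_u$. Hence $yI \subset I^j$ exactly when $y \in I^{j-1}$. This proves \eqref{boundaries}.

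Subtracting,
$$b_1(Y_n,\IF_p) \geq r a_j - (a_{j-1} + a_j + a_{j+1}) \geq (r-3)a_j \geq \frac{r}{2} \, a_j. \qedhere$$
\end{proof}

\subsection{Complexes of arbitrary dimension}
For a finitely generated $\Omega$-module $W$, let $\delta(W)$ be the Krull dimension of the $S$-module $\gr W$, with $\delta(0) = -\infty$.

\begin{lemma} \label{iwasawa}
Let $W \neq 0$ and $\delta = \delta(W)$.
\begin{itemize}
\item[(a)] $\Ext^u_\Omega(W,\Omega) = 0$ for $u < D - \delta$.
\item[(b)] $\dim R_n \otimes_\Omega W \gg p^{\delta n}$.
\item[(c)] $\dim \Tor_u^\Omega(R_n,W) \ll p^{\delta n}$ for every $u$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift a finite graded free resolution of $\gr W$ to a filtered free resolution of $W$. This exhibits $\gr \Ext^u_\Omega(W,\Omega)$ and $\gr \Tor^\Omega_u(R_n,W)$ as subquotients of $\Ext^u_S(\gr W,S)$ and $\Tor^S_u(\gr R_n,\gr W)$. Part (a) thus follows from the same statement over $S$.

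By \eqref{truncated}, the kernel of $\Omega \to R_n$ lies in the $p^n$-th power of the augmentation ideal. So (b) follows from the growth of the Hilbert function of $\gr W$.

For (c), we must bound the Koszul homology of $x_1^{p^n},\ldots,x_D^{p^n}$ on $\gr W$. Extend scalars to $\overline{\IF}_p$. The ideal generated by these elements is unchanged by linear substitutions, so we may assume that $x_1,\ldots,x_\delta$ is a system of parameters for $\gr W$. Let $h(y_1,y_2,\ldots)$ denote the total dimension of the Koszul homology of a sequence. The standard exact sequences give $h(yy',y_2,\ldots) \leq h(y,y_2,\ldots) + h(y',y_2,\ldots)$, and show that appending an element at most doubles $h$. Therefore
$$h(x_1^{p^n},\ldots,x_D^{p^n}) \leq 2^{D-\delta} p^{\delta n} \, h(x_1,\ldots,x_\delta) \ll p^{\delta n}. \qedhere$$
\end{proof}

\begin{proposition} \label{anydimension}
Let $m = \dim Y$ and suppose $m < D$. Let $m_0 \geq 0$ be such that $b_j(Y_n,\IF_p)$ is bounded in $n$ for every $j < m_0$. Then for some degree $i$,
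$$b_i(Y_n,\IF_p) \gg p^{(D-m+m_0)n} \quad \text{as } n \to \infty.$$
\end{proposition}

\begin{proof}
The complex $C_\bullet = \varprojlim C_\bullet(Y_n,\IF_p)$ consists of finitely generated free $\Omega$-modules. Its homology is $\widetilde{H}_j = \varprojlim H_j(Y_n,\IF_p)$. Since $\widetilde{H}_0 \neq 0$, the dual complex $\mathrm{Hom}_\Omega(C_\bullet,\Omega)$ is not acyclic. It lives in degrees at most $m$. By the universal coefficient spectral sequence, $\Ext^u_\Omega(\widetilde{H}_j,\Omega) \neq 0$ for some $u,j$ with $u + j \leq m$. Lemma \ref{iwasawa}(a) gives $\delta(\widetilde{H}_j) \geq D - m + j > 0$. In particular $\widetilde{H}_j$ is infinite, so $j \geq m_0$. Thus
$$\delta := \max_j \delta(\widetilde{H}_j) \geq D - m + m_0.$$

Let $i$ be the least degree in which the maximum is attained. The spectral sequence $\Tor_u^\Omega(R_n,\widetilde{H}_j) \Rightarrow H_{u+j}(Y_n,\IF_p)$ gives
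$$b_i(Y_n,\IF_p) \geq \dim R_n \otimes_\Omega \widetilde{H}_i - \sum_{j < i} \dim \Tor^\Omega_{i-j+1}(R_n,\widetilde{H}_j).$$
By Lemma \ref{iwasawa}, the first term is $\gg p^{\delta n}$ and the sum is $O(p^{(\delta-1)n})$.
\end{proof}

\section{Torsion controls the negative part of the character} \label{character}

\subsection{Notation and setup}
Let $F$ be any number field, of degree $d$. Let $\bG$ be a simply connected, absolutely almost simple $F$-group whose symmetric space $X$ has positive fundamental rank. Let $p$ be a prime and set $G = \bG(F \otimes \IQ_p)$. We work in one of two cases. Each comes with an integer $s$ and a group $\widetilde{G}$ containing $G$ as a normal subgroup.
\begin{itemize}
\item[(A)]
$\bG$ is isomorphic to $\SL_k$ over $F_\fp$ for every $\fp \mid p$, and $p \nmid 2k$. Set $s = 1$ and $\widetilde{G} = \GL_k(F \otimes \IQ_p)$.

\item[(B)]
$p$ splits completely in $F$, the group $\bG$ is split over $F_\fp$ for every $\fp \mid p$, and $p$ is large in terms of the root system of $\bG$. Set $s = 2$ and $\widetilde{G} = G$.
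\end{itemize}
The subgroup $Z(\widetilde{G})G$ is normal of finite index in $\widetilde{G}$. Fix a set $\Sigma$ of coset representatives, containing 1.

A \emph{level} is an ideal $\fa \subset \mathcal{O}_F$ which is divisible by $p$ and divides a power of $p$. The split integral model defines principal congruence subgroups $G(\fa) \subset G$, and $[G(\fa),G(\fa')] \subset G(\fa\fa')$. The group $U := G(p)$ is uniform of dimension $D := d \dim \bG$, and $U^{p^n} = G(p^{n+1})$. Let $\mu$ be the Haar measure on $G$ with $\mu(U) = 1$. It is invariant under conjugation by $Z(\widetilde{G})G$, and hence by $\widetilde{G}$.

Fix a compact open subgroup $K^p$ of the finite adelic points of $\bG$ away from $p$, and set $\Delta = \bG(F) \cap K^p$. By strong approximation \cite[Theorem 7.12]{PR}, $\Delta$ is a dense subgroup of $G$. For a compact open subgroup $K \subset G$, set $\Gamma_K = \Delta \cap K$. This is a congruence subgroup, and it is dense in $K$. In particular,
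\begin{equation} \label{index}
[\Gamma_K : \Gamma_{K'}] = [K:K'] \quad \text{for open } K' \subset K.
\end{equation}
If $K$ is $\widetilde{G}$-conjugate into $U$, then $\Gamma_K$ is torsion-free. The manifold $\Gamma_K \backslash X$ then has the homotopy type of a finite complex of dimension at most $\dim X$ \cite{BS}.

\begin{define}
Fix a degree $i$. For an open subgroup $K \subset U$, set
$$\beta(K) := \frac{\mu(K)}{|\Sigma|} \sum_{\sigma \in \Sigma} b_i(\Gamma_{\sigma K \sigma^{-1}}), \qquad \beta_p(K) := \frac{\mu(K)}{|\Sigma|} \sum_{\sigma \in \Sigma} b_i(\Gamma_{\sigma K \sigma^{-1}},\IF_p),$$
and $\tau(K) := \beta_p(K) - \beta(K)$. We abbreviate $\beta(G(\fa))$ to $\beta(\fa)$, and likewise for $\beta_p$. Finally, set
$$\tau^\ast(\fa) := \max \{ \tau(K) : G(\fa p^{2s}) \subset K \subset G(\fa) \}.$$
\end{define}

By \eqref{uct}, $\tau(K) \geq 0$, and for some $\sigma \in \Sigma$ we have
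\begin{equation} \label{extract}
(t_i + t_{i-1})(\Gamma_{\sigma K \sigma^{-1}}) \geq \tau(K)/\mu(K).
\end{equation}

\subsection{Invariance, vanishing and positivity}

\begin{lemma} \label{basic}
Let $K, K' \subset U$ be open subgroups.
\begin{itemize}
\item[(a)] If $K$ and $K'$ are conjugate under $\widetilde{G}$, then $\beta(K) = \beta(K')$.
\item[(b)] If $K'$ is normal of index $p$ in $K$, then $\beta(K) - \beta(K') \geq -\tau(K)$.
\item[(c)] For every level $\fa$ and every $\fp \mid p$, we have $\beta(\fa\fp^j) \to 0$ as $j \to \infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $L \subset G$ be a compact open subgroup and $g \in G$. Choose $\gamma \in \Delta \cap gL$. Then $\Gamma_{gLg^{-1}} = \gamma \Gamma_L \gamma^{-1}$. So $b_i(\Gamma_L)$ depends only on the $G$-conjugacy class of $L$. Conjugating $K$ by an element of $\widetilde{G}$ therefore permutes the terms of the sum defining $\beta(K)$.

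(b) Let $\Gamma' \subset \Gamma$ be normal of index $p$. The module $\IF_p[\Gamma/\Gamma']$ has $p$ composition factors, all trivial. By Shapiro's lemma, $b_i(\Gamma',\IF_p) \leq p \cdot b_i(\Gamma,\IF_p)$. Hence $\beta(K') \leq \beta_p(K') \leq \beta_p(K) = \beta(K) + \tau(K)$.

(c) For each $\sigma$, the groups $\Gamma_{\sigma G(\fa\fp^j) \sigma^{-1}}$ form a chain of finite index normal subgroups of the group with $j = 0$. Their intersection is trivial, because $\bG(F)$ injects into $\bG(F_\fp)$. By L\"{u}ck's theorem \cite{Luck}, their rational betti numbers, divided by the index, converge to the $L^2$-betti numbers of that group. All $L^2$-betti numbers of a lattice vanish when the fundamental rank is positive. This is due to Borel \cite{Borel} for cocompact lattices, and follows for all lattices by proportionality \cite{Gaboriau}.
\end{proof}

\begin{proposition}[Positivity up to Torsion] \label{positivity}
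Let $K' \subset K$ be open normal subgroups of $U$. Let $\psi = \sum_j c_j \one_{L_j}$ be a real linear combination of the characteristic functions of subgroups $K' \subset L_j \subset K$. If $0 \leq \psi \leq 1$, then
$$\sum_j c_j \beta(L_j) \geq -[K:K'] \cdot \max_{K' \subset H \subset K} \tau(H).$$
\end{proposition}

\begin{proof}
For each $\sigma \in \Sigma$, the group $K/K'$ is identified with $\Gamma_{\sigma K \sigma^{-1}}/\Gamma_{\sigma K' \sigma^{-1}}$. So it acts on $H_i(\Gamma_{\sigma K' \sigma^{-1}},\IQ)$. Let $\chi$ be the average over $\sigma$ of the characters of these representations. For a function $f$ on $K/K'$, set
$$\Theta(f) := \mu(K') \sum_{g \in K/K'} f(g) \chi(g).$$
By transfer, $\Theta(\one_H) = \beta(H)$ for every subgroup $K' \subset H \subset K$. The quantity to be bounded is thus $\Theta(\psi)$.

The value $\psi(g)$ depends only on the subgroup $H = \langle g \rangle K'$. If $H \neq K'$, then $H/K'$ is a nontrivial cyclic $p$-group. Let $H^-/K'$ be its subgroup of index $p$. The elements which generate $H$ modulo $K'$ are exactly those of $H \setminus H^-$. Therefore
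$$\psi = \psi(1) \one_{K'} + \sum_H \psi_H \cdot (\one_H - \one_{H^-}), \qquad 0 \leq \psi_H \leq 1,$$
where the sum has fewer than $[K:K']$ terms. Apply $\Theta$, and use $\beta(K') \geq 0$ and Lemma \ref{basic}(b).
\end{proof}

\section{Comparing congruence subgroups with their conjugates} \label{conjugates}
For a prime $\fp \mid p$ with residue field of order $q$, set
$$\theta_\fp := \begin{cases} 1/(q^{k-1}-1) & \text{in case (A),} \\ \kappa/p & \text{in case (B).} \end{cases}$$
The constant $\kappa$ depends only on the root system, and is chosen in the next proof. In both cases $\theta_\fp \leq 1/2$.

\begin{lemma} \label{spreading}
Let $\fa$ be a level and $\fp \mid p$. Set $K_0 = G(\fa)$, $K_1 = G(\fa\fp^s)$ and $K_2 = G(\fa\fp^{2s})$. There are $\widetilde{G}$-conjugates $L_1,\ldots,L_N$ of $K_1$, not necessarily distinct, and a number $y \geq N/2$, such that
\begin{itemize}
\item[(i)] $K_2 \subset L_j \subset K_0$ for every $j$,
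\item[(ii)] each element of $K_0 \setminus K_1$ lies in $L_j$ for at most $\theta_\fp y$ indices $j$,
\item[(iii)] each element of $K_1 \setminus K_2$ lies outside $L_j$ for at least $y$ indices $j$.
\end{itemize}
\end{lemma}

\begin{proof}
We conjugate only at $\fp$, and suppress the other components. Let $n \geq 1$ be the exponent of $\fp$ in $\fa$. A bar denotes reduction modulo $\fp$.

\emph{Case (A).} Let $\varpi$ be a uniformizer and let $\Lambda \subset F_\fp^k$ be the standard lattice. For each line $\ell \subset \Lambda/\varpi\Lambda$, let $\Lambda_\ell \subset \Lambda$ be its preimage, and set
$$L_\ell := \{ g \in \SL_k(F_\fp) : (g-1)\Lambda_\ell \subset \varpi^{n+1}\Lambda_\ell \}.$$
This gives $N = (q^k-1)/(q-1)$ conjugates of $K_1$ under $\GL_k(F_\fp)$. Take $y = q^{k-1}-1$. Then $y \geq N/2$, since $q \geq 3$. Property (i) follows from $\varpi\Lambda \subset \Lambda_\ell \subset \Lambda$.

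Let $g = 1 + \varpi^n Z \in K_0 \setminus K_1$. If $g \in L_\ell$, then $Z\Lambda \subset \varpi^{-1} Z \Lambda_\ell \subset \Lambda_\ell$. So $\ell$ is the image of the nonzero matrix $\overline{Z}$. This happens for at most one $\ell$, which proves (ii).

Let $g = 1 + \varpi^{n+1}Z \in K_1 \setminus K_2$. Then $g \in L_\ell$ exactly when $\ell$ is an eigenline of $\overline{Z}$. The matrix $\overline{Z}$ is nonzero and has trace zero, so it is not scalar. Its eigenlines therefore lie in the union of two complementary proper subspaces. Such a union contains at most $1 + (q^{k-1}-1)/(q-1) = N - y$ lines, which proves (iii).

\emph{Case (B).} Let $\mathcal{G}$ be the split model over $\IZ_p$ and $\fg$ its Lie algebra. Then $K_u = \exp(p^{n+2u}\fg)$ for $u = 0,1,2$. Let $\alpha$ be a long root, let $\xi$ be the coordinate along $\fg_\alpha$ in a Chevalley basis, and set $a = \alpha^\vee(p)$. The weights of $\alpha^\vee$ on $\fg$ lie between $-2$ and $2$, and its weight on $\fg_\alpha$ is $2$. So
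$$p^2 \fg \subset \Ad(a)\fg \subset p^{-2}\fg, \qquad \xi(\Ad(a)\fg) = p^2\IZ_p.$$
Let $h$ run over lifts to $\mathcal{G}(\IZ_p)$ of the $N$ elements of $\mathcal{G}(\IF_p)$, and set $L_h = h^{-1}aK_1a^{-1}h$. Property (i) holds.

An element of $K_0 \setminus K_2$ has the form $\exp(p^v Z)$ with $v < n+4$ and $\overline{Z} \neq 0$. If it lies in $L_h$, then
\begin{equation} \label{hypersurface}
\xi(\Ad(\overline{h})\overline{Z}) = 0.
\end{equation}
For large $p$, the adjoint representation of $\mathcal{G}_{\IF_p}$ is absolutely irreducible. So the left side of \eqref{hypersurface} is a nonzero regular function of $\overline{h}$. On the big Bruhat cell it is a nonzero Laurent polynomial, of degree bounded in terms of the root system. The complement of this cell has $O(N/p)$ rational points. By the Schwartz--Zippel bound, \eqref{hypersurface} has at most $\kappa N/(2p)$ solutions, for some $\kappa$ depending only on the root system. For $p \geq 2\kappa$, properties (ii) and (iii) hold with $y = N/2$.
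\end{proof}

\begin{proposition} \label{onestep}
Set $A := p^{2sD}$. For every level $\fa$, every $\fp \mid p$ and every $J \geq 0$,
$$\beta(\fa\fp^s) \leq \theta_\fp \cdot \beta(\fa) + \beta(\fa\fp^{s(J+1)}) + A \sum_{0 \leq j < J} \tau^\ast(\fa\fp^{sj}).$$
\end{proposition}

\begin{proof}
In the notation of Lemma \ref{spreading}, set
$$\psi := \theta_\fp (\one_{K_0} - \one_{K_1}) - (\one_{K_1} - \one_{K_2}) + \frac{1}{y} \sum_{j=1}^N (\one_{K_1} - \one_{L_j}).$$
By (i), $\psi$ vanishes on $K_2$ and outside $K_0$. By (ii), $0 \leq \psi \leq \theta_\fp$ on $K_0 \setminus K_1$. By (iii), $0 \leq \psi \leq N/y - 1 \leq 1$ on $K_1 \setminus K_2$.

Apply Proposition \ref{positivity} to $K_2 \subset K_0$, whose index is at most $A$. The last sum in $\psi$ contributes nothing, because $\beta(L_j) = \beta(K_1)$ by Lemma \ref{basic}(a). We obtain
\begin{equation} \label{differences}
\beta(\fa\fp^s) - \beta(\fa\fp^{2s}) \leq \theta_\fp \left( \beta(\fa) - \beta(\fa\fp^s) \right) + A \tau^\ast(\fa).
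\end{equation}
Sum \eqref{differences} over the levels $\fa\fp^{sj}$ with $0 \leq j < J$, and discard the term $-\theta_\fp \beta(\fa\fp^{sJ}) \leq 0$.
\end{proof}

Factor $p\mathcal{O}_F = \fp_1 \cdots \fp_r$, with repetitions, so that $r \leq d$. For $n \geq 1$, define
$$\theta := \prod_{u=1}^r \theta_{\fp_u}, \qquad \fa_{n,u,j} := p^n (\fp_1 \cdots \fp_{u-1})^s \fp_u^{sj}, \qquad T(n) := \sum_{u=1}^r \sum_{j \geq 0} \tau^\ast(\fa_{n,u,j}).$$
We allow $T(n) = \infty$. Note that $\fa_{n,1,0} = p^n\mathcal{O}_F$ and that
\begin{equation} \label{measure}
\mu(G(\fa_{n,u,j})) \leq p^{-D(n-1)-j}.
\end{equation}

\begin{corollary} \label{descent}
For every $n \geq 1$,
$$\beta(p^{n+s}) \leq \theta \cdot \beta(p^n) + A \cdot T(n).$$
\end{corollary}

\begin{proof}
Let $J \to \infty$ in Proposition \ref{onestep}. By Lemma \ref{basic}(c),
$$\beta(\fa\fp^s) \leq \theta_\fp \cdot \beta(\fa) + A \sum_{j \geq 0} \tau^\ast(\fa\fp^{sj}).$$
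Apply this with $\fa = \fa_{n,u,0}$ and $\fp = \fp_u$ for $u = 1,\ldots,r$ in turn, and use $\theta_{\fp_u} \leq 1$.
\end{proof}

\begin{theorem}[Criterion for Torsion Growth] \label{criterion}
Let $c > 0$. Suppose that $\theta < p^{-sc}$ and that $\beta_p(p^n) \gg p^{-cn}$ as $n \to \infty$. Then for every compact open subgroup $L \subset G$, there is a regular $p$-tower over $\Gamma_L \backslash X$ with
$$t_i(M_j) + t_{i-1}(M_j) \gg \vol(M_j)^{1-c/D}.$$
\end{theorem}

\begin{proof}
Suppose that $\epsilon > 0$ and $n_0$ satisfy
\begin{equation} \label{littletorsion}
\tau^\ast(\fa) \leq \epsilon \cdot \mu(G(\fa))^{c/D} \quad \text{for every level } \fa \text{ divisible by } p^{n_0}.
\end{equation}
By \eqref{measure}, $T(n) \leq C\epsilon p^{-cn}$ for $n \geq n_0$, where $C$ is independent of $\epsilon$ and $n_0$. Set $z_n = p^{cn}\beta(p^n)$. Corollary \ref{descent} gives
$$z_{n+s} \leq \theta p^{sc} z_n + Ap^{sc}C\epsilon \quad \text{for } n \geq n_0.$$
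Since $\theta p^{sc} < 1$ and $\beta_p(p^n) \leq \beta(p^n) + T(n)$,
$$\limsup_{n \to \infty} p^{cn}\beta_p(p^n) \leq \left( \frac{Ap^{sc}}{1-\theta p^{sc}} + 1 \right) C\epsilon.$$
The left side is positive by hypothesis. So there is an $\epsilon > 0$ for which \eqref{littletorsion} fails for every $n_0$.

We thus obtain levels $\fa_j$, divisible by increasing powers of $p$, and subgroups
$$G(\fa_j p^{2s}) \subset K_j \subset G(\fa_j) \quad \text{with} \quad \tau(K_j) > \epsilon \cdot \mu(K_j)^{c/D}.$$
Every $K_j$ is normalized by $G(p^{2s})$. After passing to a subsequence, we may assume that the $K_j$ are nested and contained in $G(p^{2s})$, that \eqref{extract} holds for all of them with the same $\sigma$, and that $\sigma K_1 \sigma^{-1} \subset L$. The manifolds $M_j = \Gamma_{\sigma K_j \sigma^{-1}} \backslash X$ then form a regular $p$-tower over $\Gamma_L \backslash X$. By \eqref{index}, $\vol(M_j)$ is proportional to $\mu(K_j)^{-1}$. The bound follows from \eqref{extract}.
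\end{proof}

\section{Applications} \label{applications}

\subsection{Towers over a fixed hyperbolic 3-manifold} \label{fixed}
Let $(F,B)$ and $p$ be as in Theorem \ref{introfixed}, and let $\bG$ be the norm one group of $B$. We are in case (A), with $k = 2$ and $D = 3d \geq 6$. Take $i = 1$, so that $t_{i-1} = 0$. Since $p^f - 1 \geq (p-1)^f$ for every $f \geq 1$, and $d \geq 2$,
\begin{equation} \label{thetabound}
\theta \leq (p-1)^{-d} < p^{-1}.
\end{equation}
Apply Proposition \ref{threemanifold}, for each $\sigma \in \Sigma$, to the compact cores of the manifolds attached to the uniform groups $\sigma U \sigma^{-1}$ and $\sigma G(p^n) \sigma^{-1}$. For $n \geq 2$, this gives
\begin{equation} \label{modpbounds}
\beta_p(p^n) \geq \frac{1}{2} p^{1-n} \geq p^{-n}, \qquad \beta_p(p^{n+1}) \geq \frac{\beta_p(p^n)}{6dp}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{introfixed}]
Since $M_0$ is congruence, it is covered by $\Gamma_L \backslash \IH^3$ for suitable $K^p$ and $L$. By \eqref{thetabound} and \eqref{modpbounds}, Theorem \ref{criterion} applies with $c = 1$. This gives the tower.

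Now suppose $p\mathcal{O}_F = \fp^e$. By the first inequality of \eqref{twobounds}, applied for each $\sigma$, there is a constant $C_1$ with $\beta(p^n) \leq C_1p^{-n}$ for all $n$. Fix $h \geq 1$ such that $C_1((p\theta)^h + 2p^{-h}) \leq 1/2$, and set
$$T'(n) := \sum_{v = en}^{e(n+2h)} \tau^\ast(\fp^v).$$
For $en \leq v < e(n+h)$, Proposition \ref{onestep} with $J = e(n+2h) - v - 1$ gives
$$\beta(\fp^{v+1}) \leq \theta_\fp \cdot \beta(\fp^v) + \beta(p^{n+2h}) + AT'(n).$$
Iterate this $eh$ times. Since $\theta_\fp \leq 1/2$,
$$\beta(p^{n+h}) \leq \theta^h \beta(p^n) + 2\beta(p^{n+2h}) + 2AT'(n) \leq \frac{1}{2}p^{-n-h} + 2AT'(n).$$
On the other hand, $\beta(p^{n+h}) \geq p^{-n-h} - T'(n)$ by \eqref{modpbounds}. Hence $T'(n) \gg p^{-n}$. So for every $n$, some subgroup $G(p^{n+2h+2}) \subset K \subset G(p^n)$ has $\tau(K) \gg p^{-n}$.

Conjugation by an element of $\Sigma$ changes levels by a bounded amount. By \eqref{extract}, there is thus a constant $h'$ such that, for every large $n$, some subgroup $G(p^{n+h'}) \subset K \subset G(p^n)$ has $t_1(\Gamma_K) \gg p^{(D-1)n}$. Let $n$ run through the large multiples of $h'$. The resulting groups are nested, have bounded successive indices, and are normal in $G(p^{h'})$.
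\end{proof}

\subsection{Trace fields of large degree}

\begin{proof}[Proof of Theorem \ref{intronearlyexponential}]
In this proof, $C$ denotes an absolute constant which may change from line to line. By Lemma \ref{smalldiscriminant}, there are fields $F$ of arbitrarily large even degree $d \geq 10$, with one complex place, such that $|\disc F| \leq e^{Cd}$. Let $B$ be the quaternion algebra ramified exactly at the $d-2$ real places. It is a division algebra, so the associated manifolds are closed.

Take $p = 3$. Use a maximal order $\mathcal{O}$ to define $K^p$ and the integral structure at $3$. The volume formula \cite[Theorem 11.1.3]{MR} reads
$$\vol(\mathcal{O}^1 \backslash \IH^3) = \frac{|\disc F|^{3/2} \zeta_F(2)}{(4\pi^2)^{d-1}}.$$
We have $\zeta_F(2) \leq \zeta(2)^d$ and $[\mathcal{O}^1 : \Gamma_U] \leq 3^{3d}$. Also, the volumes of hyperbolic 3-manifolds are bounded away from zero. So $V := \vol(\Gamma_U \backslash \IH^3)$ satisfies
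\begin{equation} \label{basevolume}
C^{-1} \leq V \leq e^{Cd}.
\end{equation}

We apply Corollary \ref{descent} with $n = d$. Here $A = 3^{6d}$, and $\theta \leq 2^{-d} \leq 1/(36d)$ by \eqref{thetabound}. Using \eqref{modpbounds} and $\tau(G(3^{d+1})) \leq \tau^\ast(3^d) \leq T(d)$, we find
$$\frac{\beta_p(3^d)}{18d} \leq \beta_p(3^{d+1}) \leq \beta(3^{d+1}) + T(d) \leq \frac{\beta_p(3^d)}{36d} + (A+1)T(d).$$
Since $\beta_p(3^d) \geq 3^{-d}$, it follows that $T(d) \geq e^{-Cd}$.

Because $\sum_{u,j} (j+1)^{-2} < 2d$, there are indices $u,j$ and an open subgroup $K \subset G(\fa_{d,u,j})$ with
$$\tau(K) \geq e^{-Cd}(j+1)^{-2}.$$
Choose $\sigma$ as in \eqref{extract}, and set $M = \Gamma_{\sigma K \sigma^{-1}} \backslash \IH^3$. Comparing $\sigma K \sigma^{-1}$ and $U$ with their intersection, \eqref{index} gives $\vol(M) = V/\mu(K)$. By \eqref{extract} and \eqref{basevolume},
$$t_1(M) \geq e^{-Cd}(j+1)^{-2} \cdot \vol(M).$$
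By \eqref{measure} and \eqref{basevolume}, $\log \vol(M) \geq d^2 + j + 1$ once $d$ is large. So $d \leq \sqrt{\log \vol(M)}$ and $j + 1 \leq \log \vol(M)$. This gives the stated bound on torsion.

It remains to bound the injectivity radius. Let $1 \neq \gamma \in \pi_1(M)$. The algebraic integer $2 - \tr \gamma$ is the reduced norm of $\gamma - 1$, so it is nonzero. It is divisible by $3^{2d}$, since $\gamma$ is conjugate into $G(3^d)$. Its absolute value at each real place is at most 4. Taking the norm to $\IQ$, we see that at the complex place
$$|2 - \tr \gamma|^2 \geq 3^{2d^2} \cdot 4^{2-d}.$$
The translation length $\ell(\gamma)$ satisfies $|\tr \gamma| \leq 2\cosh(\ell(\gamma)/2)$. So the injectivity radius of $M$ tends to infinity with $d$.
\end{proof}

\subsection{Congruence subgroups of $\SL_3(\IZ)$}

\begin{proof}[Proof of Theorem \ref{introsl3}]
Take $\bG = \SL_3$ over $\IQ$, with $\Delta = \SL_3(\IZ[1/p])$. We are in case (A), with $D = 8$ and $\theta = 1/(p^2-1) < p^{-1}$.

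Let $K \subset U$ be an open subgroup. The group $\Gamma_K$ has a finite classifying complex of dimension 3 \cite{Soule}, so $t_3(\Gamma_K) = 0$. By the congruence subgroup property \cite{BLS}, its profinite completion is $K^p \times K$. Every open subgroup of $U$ is topologically generated by at most 8 elements. Hence $b_1(\Gamma_K,\IF_p)$ is bounded independently of $K$, and so is $t_1(\Gamma_K)$.

Proposition \ref{anydimension}, with $m = 3$ and $m_0 = 2$, gives a degree $i$ in which $\beta_p(p^n) \gg p^{-n}$. Necessarily $i = 2$ or $i = 3$. Theorem \ref{criterion}, with $c = 1$ and $L = U$, gives a tower in which $t_1 + t_2 + t_3 \gg \vol^{7/8}$. After discarding finitely many terms, the same bound holds for $t_2$.
\end{proof}

\subsection{Higher dimensional locally symmetric spaces}

\begin{proof}[Proof of Theorem \ref{introgeneral}]
Let $m = \dim X$. Infinitely many primes $p$ split completely in a finite extension of $F$ which splits $\bG$. All large such primes fall under case (B). Since $d > 2m$, we have $\theta = (\kappa/p)^d < p^{-2m}$ when $p$ is large enough. Fix such a prime, and choose $K^p$ and $L$ so that $\Gamma_L \backslash X$ covers $M_0$.

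Proposition \ref{anydimension}, with $m_0 = 0$, gives a degree $i$ in which $\beta_p(p^n) \gg p^{-mn}$. The first assertion now follows from Theorem \ref{criterion} with $c = m$.

For the second assertion, let $X$ be irreducible. If the Lie algebra of its isometry group is absolutely simple, take $F$ totally real. Otherwise that Lie algebra is complex, and we take $F$ with exactly one complex place. By Borel and Harder \cite{BH}, there is a simply connected, absolutely almost simple $F$-group $\bG$ which has the given Lie algebra at one archimedean place and is compact at all the others. Its symmetric space is $X$, and its arithmetic quotients are compact when $d > 2$. Now let $d$ be large in terms of $m$ and $\epsilon$.
\end{proof}

\begin{remark}
For $X = \IH^m$ with $m \geq 5$ odd, one may take for $\bG$ the spin group of a quadratic form over a totally real field which has signature $(m,1)$ at one place and is definite at the others. The exponent in Theorem \ref{introgeneral} is then $1 - \frac{2}{d(m+1)}$.
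\end{remark}

\appendix
\section{Fields with one complex place and small discriminant} \label{fields}
The following construction is that of Belolipetsky and Lubotzky \cite{BeLu}.

\begin{lemma} \label{smalldiscriminant}
There are a constant $C$ and number fields $F$ of arbitrarily large even degree $d$, each with exactly one complex place, such that $|\disc F| \leq e^{Cd}$.
\end{lemma}

\begin{proof}
Infinite totally real class field towers \cite{Martinet} provide totally real fields $E$ of arbitrarily large degree $g \geq 2$ with $(\disc E)^{1/g}$ bounded. By Minkowski's theorem, there is a nonzero $y \in \mathcal{O}_E$ whose conjugates satisfy
$$|y_1| \leq 2^{g-1}(\disc E)^{1/2}, \qquad |y_2|,\ldots,|y_g| \leq 1/2.$$
The norm of $y$ is a nonzero integer, so $|y_1| > 1$. Hence $1 - y^2$ is negative at exactly one place of $E$, and its norm has absolute value at most $4^g \disc E$. The field $F = E(\sqrt{1-y^2})$ has degree $2g$ and one complex place, and
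$$|\disc F| \leq (\disc E)^2 \cdot |N_{E/\IQ}(4 - 4y^2)| \leq 16^g (\disc E)^3. \qedhere$$
\end{proof}

\end{document}
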